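\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Surjectivity of bi-invariant operators on distributions]{Surjectivity of bi-invariant differential operators on spaces of distributions over Lie groups}
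\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Ehrenpreis, every non-zero differential operator with constant coefficients is surjective on $\D'(\R^d)$. We extend this theorem to non-commutative groups. More precisely, we prove:
\begin{itemize}
\item[$(i)$] Every non-zero bi-invariant differential operator on a simply connected nilpotent, or more generally completely solvable, Lie group $G$ is surjective on $\D'(G)$.
\item[$(ii)$] On an arbitrary connected Lie group, every such operator is surjective on $\D'(U)$ for each open set $U$ that carries a strictly convex exhaustion function.
\item[$(iii)$] Statement $(i)$ fails for general simply connected solvable groups, although its analogue for smooth functions is known to hold for all of them.
\end{itemize}
The main tool is a Carleman estimate that is valid for all bi-invariant operators and all strictly convex weights. It yields Runge approximation at polynomial cost, which we transfer to distributions by regularization.
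\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the solvability of invariant linear differential equations on Lie groups in spaces of distributions. A non-zero operator with constant coefficients is surjective on $\E(\R^d)$ and, as Ehrenpreis \cite{Eh} showed, on $\D'(\R^d)$. Both facts remain true on convex open sets \cite[Sections 10.6 and 10.7]{H2}. On a non-commutative group a left-invariant operator need not even be locally solvable, as Lewy's operator on the Heisenberg group shows. The natural counterparts of constant coefficient operators are the bi-invariant ones, which leads to the following question.

\begin{question}\label{q}
Let $G$ be a simply connected Lie group and let $P\neq0$ be a bi-invariant differential operator on $G$. Is $P:\D'(G)\to\D'(G)$ surjective
\begin{itemize}
\item[$(i)$] if $G$ is nilpotent?
\item[$(ii)$] if $G$ is solvable?
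\end{itemize}
\end{question}

The corresponding questions for smooth functions were settled in the 1970s. Ra\"is \cite{Ra} constructed fundamental solutions on nilpotent groups. Local solvability was proved by Helgason \cite{He} for semisimple groups, by Duflo and Ra\"is \cite{DR} and Rouvi\`ere \cite{Ro} for solvable groups, and by Duflo \cite{Du} in general. Rouvi\`ere adapted H\"ormander's $L^2$-inequalities and obtained solvability on every relatively compact open subset of a simply connected solvable group. Wigner \cite{Wi} (for nilpotent groups) and Duflo and Wigner \cite{DW} then established $P$-convexity for supports. As a result, $P\E(G)=\E(G)$ in both cases of Question \ref{q}.

A distribution may have infinite order, and for this reason surjectivity on $\D'(G)$ requires control of singular supports as well. Such control is available for operators of real principal type \cite{DH}, and the Casimir operator of a semisimple group was studied by Rauch and Wigner \cite{RW} through its null geodesics. On Riemannian symmetric spaces of non-compact type, Eguchi \cite{Eg} proved surjectivity on distributions by means of Paley--Wiener theorems. A general bi-invariant operator, however, has complex coefficients and characteristics of high multiplicity. As far as we know, Question \ref{q} has remained open even for nilpotent groups.

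We show that the answer to $(i)$ is affirmative and that the answer to $(ii)$ is negative. The positive results hold more generally for \emph{semi-invariant} operators. These are the left-invariant operators with $\Ad(a)P=\chi(a)P$, $a\in G$, for some character $\chi$ of $G$.

\begin{theorem}\label{main-solv}
Let $G$ be a simply connected solvable Lie group with Lie algebra $\g$. Suppose that
\begin{equation}\label{sector}
|\im\lambda|\leq|\re\lambda|\quad\text{for all } X\in\g\text{ and all eigenvalues }\lambda\text{ of }\ad X.
\end{equation}
Then every non-zero semi-invariant differential operator on $G$ is surjective on $\D'(G)$.
\end{theorem}

\noindent Condition \eqref{sector} holds for nilpotent groups and for completely solvable groups, for which all these eigenvalues are real. We deduce Theorem \ref{main-solv} from a result on arbitrary Lie groups. A smooth real function $\psi$ is called \emph{strictly convex} if its second derivative along every curve $t\mapsto g\exp(tX)$, $X\neq0$, is positive.

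\begin{theorem}\label{main-convex}
Let $G$ be a connected Lie group and let $U\subseteq G$ be an open set that has a strictly convex exhaustion function. Then every non-zero semi-invariant differential operator on $G$ is surjective on $\D'(U)$ and on $\E(U)$.
\end{theorem}

Some restriction on the eigenvalues is needed in Theorem \ref{main-solv}. Recall that a simply connected solvable group is \emph{exponential}, i.e., $\exp$ is a diffeomorphism, precisely if no $\ad X$ has a non-zero purely imaginary eigenvalue.

\begin{theorem}\label{main-counter}\mbox{}
\begin{itemize}
\item[$(i)$] The Casimir operator of the four-dimensional simply connected oscillator group is not surjective on distributions.
\item[$(ii)$] Let $G$ be simply connected and solvable. The Casimir operator of $T^*G=G\ltimes\g^*$ is surjective on $\D'(T^*G)$ if and only if $G$ is exponential.
\end{itemize}
\end{theorem}

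\noindent Our results do not decide the case of general operators on exponential groups that violate \eqref{sector}; see Problem \ref{prob}.

The proof of Theorem \ref{main-convex} has two parts. In Section \ref{sect-carleman} we prove a Carleman estimate by means of a non-commutative version of Tr\`eves' identity \cite{Tr}. Here we move invariant distributions along adjoint vector fields, a device due to Kashiwara and Vergne \cite{KV}. In Section \ref{sect-surj} we derive a Runge theorem with polynomial cost, that is, an estimate of the type of the condition $(\Omega)$ of Vogt and Wagner \cite{MV}, and we pass from smooth to distributional zero solutions. For this step we use a technique of Debrouwere and Kalmes \cite{DK}, who transfer such estimates for convolution operators on $\R^d$ by mollifying at a scale tied to the required accuracy. They assume surjectivity on distributions. Mollifiers with many vanishing moments allow us to obtain it as a conclusion. Theorems \ref{main-solv} and \ref{main-counter} are shown in Section \ref{sect-solv}, and Section \ref{sect-prelim} contains the necessary preliminaries.

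\section{Preliminaries}\label{sect-prelim}

Throughout, $G$ is a connected real Lie group of dimension $d$. We identify $\g$ with $\R^d$ by choosing a basis, and we write $e^x=\exp x$. Integrals over $G$ refer to a \emph{right} Haar measure, which we also use to identify functions with distributions. For $A\subseteq G$ we denote by $\|f\|_{A,k}$ the supremum over $A$ of the left-invariant derivatives of $f$ of order at most $k$, and we put $\|f\|_k=\|f\|_{G,k}$. The letter $C$ stands for constants that may change from line to line.

\subsection{Invariant differential operators}
For a complex polynomial $p$ on $\R^d$ and a function $F$ that is smooth near $0\in\g$ we set $\langle p,F\rangle=(p(\partial)F)(0)$. With $p^{(\alpha)}=\partial^\alpha p$, Leibniz' rule gives
\begin{equation}\label{leibniz}
\langle p,x^\alpha F\rangle=\langle p^{(\alpha)},F\rangle .
\end{equation}
Every left-invariant differential operator $P$ on $G$ has the form
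\[
Pu(g)=\langle p,\,x\mapsto u(ge^x)\rangle
\]
for a unique polynomial $p$, and the order $m$ of $P$ is the degree of $p$. The operator $P$ is semi-invariant with character $\chi$ if and only if
\begin{equation}\label{semi}
\langle p,F\circ\Ad(a)\rangle=\chi(a)\langle p,F\rangle\qquad\text{for all } a\in G \text{ and all } F.
\end{equation}
It is bi-invariant if and only if this holds with $\chi=1$. By the right invariance of the measure, the transpose $P^t$ corresponds to $p(-\,\cdot)$. Hence $P^t$ is semi-invariant if $P$ is. Left-invariant operators commute with left translations and with right-invariant differential operators.

\subsection{Convex functions}
Let $\psi$ be a smooth real function on an open set $U\subseteq G$. For $g\in U$ we define the symmetric bilinear form $H_g$ on $\g$ by
\begin{equation}\label{hessian}
\psi(ge^x)=\psi(g)+\psi'_g(x)+\tfrac12H_g(x,x)+O(|x|^3),
\end{equation}
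where $\psi'_g$ is linear. Thus $\psi$ is strictly convex if and only if each $H_g$ is positive definite. We call $\psi$ an \emph{exhaustion function} if $\{\psi\leq c\}$ is compact for every $c\in\R$.

\subsection{Regularization}
For $\rho\in\D(\g)$ supported near $0$ we set
\[
S^\rho h(g)=\int_\g\rho(x)h(e^xg)\,dx .
\]
This is an average of left translations, so it commutes with all left-invariant operators. It extends to distributions by the formula
\begin{equation}\label{kernel}
S^\rho h(g)=\big\langle h,\;g'\mapsto \rho(\log(g'g^{-1}))J(g'g^{-1})\big\rangle,
\end{equation}
where $J$ is a positive smooth function near the identity. Its transpose is
\[
(S^\rho)^t\varphi(g)=\int_\g\rho(x)\Delta(e^x)\varphi(e^{-x}g)\,dx
\]
for a positive character $\Delta$ of $G$.

Let $L\geq1$. Choose $\rho\in\D(\g)$ with $\int\rho\,dx=1$ and $\int x^\alpha\rho\,dx=0$ for $0<|\alpha|<L$. We write $S_\varepsilon$ for the operator that belongs to $\varepsilon^{-d}\rho(\cdot/\varepsilon)$, and we call $(S_\varepsilon)$ a \emph{regularization of order} $L$.

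\begin{lemma}\label{reg}
Let $W\subseteq G$ be open and relatively compact, let $K\subseteq W$ be compact, and let $k,N\in\N$. There are $C,\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$.
\begin{itemize}
\item[$(i)$] If $h\in\D'(W)$ and $|\langle h,\varphi\rangle|\leq M\|\varphi\|_N$ for all $\varphi\in\D(W)$, then $S_\varepsilon h$ is smooth near $K$ and $\|S_\varepsilon h\|_{K,k}\leq CM\varepsilon^{-N-k-d}$.
\item[$(ii)$] $\|S_\varepsilon h-h\|_{K,k}\leq C\varepsilon^L\|h\|_{W,k+L}$ for all $h\in\E(W)$.
\item[$(iii)$] $S^t_\varepsilon\varphi\in\D(W)$ and $\|S^t_\varepsilon\varphi-\varphi\|_k\leq C\varepsilon^L\|\varphi\|_{k+L}$ for all $\varphi\in\D(K)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part $(i)$ follows by differentiating \eqref{kernel}. For $(ii)$ and $(iii)$, expand $h(e^{\varepsilon x}g)$ and $\Delta(e^{\varepsilon x})\varphi(e^{-\varepsilon x}g)$ in powers of $\varepsilon x$ and use the moment conditions.
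\end{proof}

\section{A Carleman estimate for semi-invariant operators}\label{sect-carleman}

In this section and the next one, $P\neq0$ is a semi-invariant operator of order $m$ with polynomial $p$. We prove the following estimate.

\begin{theorem}\label{carleman}
Let $\psi$ be strictly convex on an open set $U\subseteq G$ and let $K\subseteq U$ be compact. There are $C>0$ and $\tau_0\geq1$ such that
\[
\tau^m\int e^{2\tau\psi}|u|^2\,dg\leq C\int e^{2\tau\psi}|Pu|^2\,dg,\qquad u\in\D(K),\ \tau\geq\tau_0 .
\]
\end{theorem}

Let $\bar p$ be the polynomial whose coefficients are the conjugates of those of $p$. For $F$ smooth near $0\in\g\times\g$ we put
\[
\langle T,F\rangle=p(\partial_x)\bar p(\partial_y)F(x,y)\big|_{x=y=0}.
\]
Semi-invariance enters only through the next lemma.

\begin{lemma}\label{gauge}
Let $a,b$ be smooth maps from a neighborhood of $0\in\g\times\g$ to $G$ that send $0$ to the identity, and set
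\[
\Theta(x,y)=\big(\Ad(a(x,y))x,\ \Ad(b(x,y))y\big).
\]
There is a smooth function $k$ near $0$ with $k(0)=1$ such that $\langle T,F\circ\Theta\rangle=\langle T,kF\rangle$ for all $F$.
\end{lemma}
\begin{proof}
Let $Y_1,\ldots,Y_{2d}$ be the vector fields $([A,x],0)$ and $(0,[A,y])$ on $\g\times\g$, where $A$ runs through the basis of $\g$. Differentiating \eqref{semi} and its complex conjugate, we find constants $c_i$ with $\langle T,Y_iF\rangle=c_i\langle T,F\rangle$ for all $F$. Consequently, if $Y=\sum_i\gamma_iY_i$ with smooth coefficients $\gamma_i$, then
\begin{equation}\label{div}
\langle T,YF\rangle=\langle T,\mu F\rangle,\qquad\text{where }\mu=\sum_i(c_i\gamma_i-Y_i\gamma_i).
\end{equation}

For $t\in[0,1]$ we define $\Theta_t(x,y)=(\Ad(a(tx,ty))x,\Ad(b(tx,ty))y)$. These maps fix $0$ and their differential at $0$ is the identity. Hence they are diffeomorphisms near $0$. They depend smoothly on $t$, and $\Theta_0=\operatorname{id}$, $\Theta_1=\Theta$. Since
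\[
\partial_t\Ad(a_t)x=[\dot a_ta_t^{-1},\Ad(a_t)x]
\]
for every curve $a_t$ in $G$, we have $\partial_t\Theta_t=Y^t\circ\Theta_t$ with $Y^t=\sum_i\gamma_{i,t}Y_i$ and $\gamma_{i,t}(0)=0$. Let $\mu_t$ be the function associated with $Y^t$ in \eqref{div}. As the $Y_i$ vanish at $0$, we have $\mu_t(0)=0$.

Given $F$, we define $F_t$ by
\[
F_t\circ\Theta_t=(F\circ\Theta)\exp\int_0^t\mu_s\circ\Theta_s\,ds .
\]
Then $\partial_tF_t=\mu_tF_t-Y^tF_t$, so $\langle T,F_t\rangle$ is independent of $t$ by \eqref{div}. Finally, $F_0=F\circ\Theta$ and $F_1=kF$, where $k\circ\Theta=\exp\int_0^1\mu_s\circ\Theta_s\,ds$.
\end{proof}

We apply Lemma \ref{gauge} to a map that completes two short geodesic segments to a parallelogram. Geometrically, it is given by reflecting in the midpoint of a diagonal. For small $x,y\in\g$ let $z=\log(e^{-y}e^x)$ and define $\Theta(x,y)=(x',y')$ by
\begin{equation}\label{theta}
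x'=\Ad(e^{-z/2}e^{-y})x,\qquad y'=\Ad(e^{-z/2})y .
\end{equation}
We write $O_j$ for terms that vanish to order $j$ at $(x,y)=0$.

\begin{lemma}\label{parallelogram}
It holds that $e^xe^{y'}=e^ye^{x'}=\exp(x'+y'+O_3)$.
\end{lemma}
\begin{proof}
The first equality follows from
\[
e^{x'}e^{-y'}=e^{-z/2}(e^{-y}e^xe^y)e^{-y}e^{z/2}=e^{-z/2}e^ze^{z/2}=e^{-y}e^x .
\]
Since $z=x-y+O_2$, we have $x'=x+\frac12[x,y]+O_3$ and $y'=y-\frac12[x,y]+O_3$. The Campbell--Hausdorff formula now gives
\[
\log(e^xe^{y'})=x+y+O_3=x'+y'+O_3. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{carleman}]
Let $u\in\D(K)$, $w=e^{2\tau\psi}$ and $v=wu$. Then
\[
\int w|Pu|^2\,dg=\langle T,I\rangle,\qquad I(x,y)=\int w(g)\,u(ge^x)\,\overline{u(ge^y)}\,dg .
\]
For fixed small $(x,y)$ we substitute $h=ge^xe^{y'}=ge^ye^{x'}$. This preserves the right Haar measure, and $ge^x=he^{-y'}$, $ge^y=he^{-x'}$. Hence $I=F\circ\Theta$, where
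\[
F(x',y')=\int e^{2\tau\Phi(h,x',y')}\,\overline{v(he^{-x'})}\,v(he^{-y'})\,\frac{dh}{w(h)}
\]
and
\[
\Phi(h,x',y')=\psi(g)+\psi(h)-\psi(he^{-x'})-\psi(he^{-y'}).
\]
In the last formula $g$ is regarded as a smooth function of $(h,x',y')$, which is possible because $\Theta$ is a local diffeomorphism. Lemma \ref{parallelogram} gives $g=h\exp(-x'-y'+O_3)$. Therefore \eqref{hessian} yields
\begin{equation}\label{phi}
\Phi(h,x',y')=H_h(x',y')+O_3 .
\end{equation}

From now on we omit the primes. By Lemma \ref{gauge} we have $\int w|Pu|^2\,dg=\langle T,kF\rangle$, where $k$ depends neither on $u$ nor on $\tau$. Let $M_{\alpha\beta}(h,\tau)$ be the coefficient of $x^\alpha y^\beta$ in the Taylor series of $k(x,y)e^{2\tau\Phi(h,x,y)}$, and put
\[
V_\alpha(h)=\langle\bar p^{(\alpha)},\,x\mapsto v(he^{-x})\rangle .
\]
These functions are supported in $K$ and vanish for $|\alpha|>m$. Using \eqref{leibniz} in both variables, we obtain the identity
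\begin{equation}\label{treves}
\int w|Pu|^2\,dg=\int\sum_{|\alpha|,|\beta|\leq m}M_{\alpha\beta}(h,\tau)\,\overline{V_\alpha(h)}\,V_\beta(h)\,\frac{dh}{w(h)} .
\end{equation}

The numbers $\tau^{-(|\alpha|+|\beta|)/2}M_{\alpha\beta}(h,\tau)$ are the Taylor coefficients of
\[
k(\tau^{-1/2}x,\tau^{-1/2}y)\,\exp\big(2\tau\Phi(h,\tau^{-1/2}x,\tau^{-1/2}y)\big).
\]
By \eqref{phi} and $k(0)=1$, they converge as $\tau\to\infty$, uniformly for $h\in K$, to the Taylor coefficients $E_{\alpha\beta}(h)$ of $e^{2H_h(x,y)}$.

Since $H_h$ is positive definite, $H_h(x,y)=\sum_i\ell_i(x)\ell_i(y)$ for a basis $\ell_1,\ldots,\ell_d$ of real linear forms. Thus
\[
e^{2H_h(x,y)}=\sum_\gamma\frac{2^{|\gamma|}}{\gamma!}\,\ell(x)^\gamma\ell(y)^\gamma .
\]
The $\ell^\gamma$ with $|\gamma|\leq m$ are homogeneous and form a basis of the polynomials of degree at most $m$. It follows that the real symmetric matrix $(E_{\alpha\beta}(h))_{|\alpha|,|\beta|\leq m}$ is positive definite. It depends continuously on $h\in K$. Taking real parts in \eqref{treves}, we find $c>0$ and $\tau_0\geq 1$ such that
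\[
\int w|Pu|^2\,dg\geq c\sum_{|\alpha|\leq m}\tau^{|\alpha|}\int|V_\alpha|^2\,\frac{dh}{w},\qquad\tau\geq\tau_0 .
\]
For some $\alpha$ with $|\alpha|=m$ the polynomial $\bar p^{(\alpha)}$ is a non-zero constant. For this $\alpha$ the function $V_\alpha$ is a fixed non-zero multiple of $v=wu$, and the theorem follows.
\end{proof}

A first consequence is an analogue of the classical theorems on the convex hulls of supports and singular supports.

\begin{corollary}\label{supports}
Let $\psi$ be strictly convex on $U$, let $u\in\E'(U)$ and let $a\in\R$.
\begin{itemize}
\item[$(i)$] If $Pu$ vanishes on $\{\psi>a\}$, then so does $u$.
\item[$(ii)$] If $Pu$ is smooth on $\{\psi>a\}$, then so is $u$.
\end{itemize}
\end{corollary}
\begin{proof}
$(i)$ Apply Theorem \ref{carleman} to $S_\varepsilon u$. Let first $\tau\to\infty$ and then $\varepsilon\to0$.

$(ii)$ Every right-invariant derivative of $u$ satisfies the same hypothesis. It therefore suffices to show that $u$ is square integrable on $\{\psi>a_2\}$ for each $a_2>a$. Choose $a_1\in(a,a_2)$, a compact neighborhood $K\subseteq U$ of $\supp u$, and $b>a_2$ with $\psi\leq b$ on $K$. Let $N$ be the order of $Pu$. Take a regularization of order $L$, where
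\[
L\geq1+(N+d+1)\frac{b-a_2}{a_2-a_1}.
\]
For large $\nu$ put $u_\nu=S_{2^{-\nu-1}}u-S_{2^{-\nu}}u\in\D(K)$. By Lemma \ref{reg} we have $|Pu_\nu|\leq C2^{\nu(N+d)}$ everywhere and $|Pu_\nu|\leq C2^{-\nu L}$ on $\{\psi\geq a_1\}$. Theorem \ref{carleman} gives
\[
\|u_\nu\|_{L^2(\{\psi>a_2\})}\leq C\big(2^{\nu(N+d)}e^{-\tau(a_2-a_1)}+2^{-\nu L}e^{\tau(b-a_2)}\big).
\]
If $\tau$ is defined by $e^{\tau(a_2-a_1)}=2^{\nu(N+d+1)}$, the right-hand side is at most $C2^{-\nu}$. Summation over $\nu$ completes the proof.
\end{proof}

\section{Surjectivity on convex open sets}\label{sect-surj}

We now prove Theorem \ref{main-convex}. Let $\psi$ be a strictly convex exhaustion function of $U$ and put $U_c=\{\psi<c\}$. Then $\overline{U_a}$ is a compact subset of $U_b$ whenever $a<b$. We begin with solvability on the sets $U_c$.

\begin{lemma}\label{semiglobal}
Let $c\in\R$.
\begin{itemize}
\item[$(i)$] There are $C,\tau_0>0$ such that for all $\tau\geq\tau_0$ and $f\in L^2(U_c)$ there is $u\in L^2(U_c)$ with $Pu=f$ and
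\[
\|e^{-\tau\psi}u\|_{L^2(U_c)}\leq C\|e^{-\tau\psi}f\|_{L^2(U_c)}.
\]
\item[$(ii)$] For every $f\in\D'(U)$ there is $u\in\D'(U_c)$ with $Pu=f$ in $U_c$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Theorem \ref{carleman} for $P^t$ shows that
\[
|\langle f,\varphi\rangle|\leq C\|e^{-\tau\psi}f\|_{L^2}\|e^{\tau\psi}P^t\varphi\|_{L^2},\qquad\varphi\in\D(U_c).
\]
The assertion follows from the Hahn--Banach theorem.

$(ii)$ The distribution $f$ has finite order on $U_c$. By Sobolev's inequality there are finitely many right-invariant differential operators $R_i$ such that $|\langle f,\varphi\rangle|\leq\sum_i\|R_i\varphi\|_{L^2}$ for all $\varphi\in\D(U_c)$. Hence $f=\sum_iR_i^tf_i$ in $U_c$ with $f_i\in L^2(U_c)$. The $R_i$ commute with $P^t$, so the $R_i^t$ commute with $P$. Solve $Pu_i=f_i$ by $(i)$ and put $u=\sum_iR_i^tu_i$.
\end{proof}

The next result is the Runge theorem with polynomial cost.

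\begin{proposition}\label{runge}
Let $a<b<c$. There are $C,s>0$ with the following property. For every $h\in\E(U_b)$ with $Ph=0$ and $\|h\|_{U_b,m}\leq1$, and for every $\delta\in(0,1)$, there is $r\in L^2(U_c)$ such that
\[
Pr=0,\qquad\|h-r\|_{L^2(U_a)}\leq\delta,\qquad\|r\|_{L^2(U_c)}\leq C\delta^{-s}.
\]
\end{proposition}
\begin{proof}
Choose $a'\in(a,b)$ and $\theta\in\D(U_b)$ with $\theta=1$ on $U_{a'}$. The function $f=P(\theta h)$ is bounded by a constant and vanishes on $U_{a'}$. Hence $\|e^{-\tau\psi}f\|_{L^2}\leq Ce^{-\tau a'}$. Let $u$ be the solution given by Lemma \ref{semiglobal}$(i)$ and set $r=\theta h-u$. Then $Pr=0$ and, with a constant $C_1\geq1$,
\[
\|h-r\|_{L^2(U_a)}\leq C_1e^{-\tau(a'-a)},\qquad\|r\|_{L^2(U_c)}\leq C_1e^{\tau(c-a')}.
\]
It remains to take $\tau=\tau_0+(a'-a)^{-1}\log(C_1/\delta)$.
\end{proof}

The polynomial bound allows us to extend the singularities of a zero solution to a larger set.

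\begin{proposition}\label{runge-dist}
Let $a<b<c$, let $h\in\D'(U_b)$ satisfy $Ph=0$, and let $\delta>0$. There is $\tilde h\in\D'(U_c)$ with $P\tilde h=0$ such that the restriction of $h-\tilde h$ to $U_a$ is a continuous function bounded by $\delta$.
\end{proposition}
\begin{proof}
Fix $a<a_1<a_2<a_3<b$ and let $N$ be the order of $h$ on $U_{a_3}$. The constants below may depend on $h$.

We first approximate $h$ in a weak norm. Let $h_\eta=S_\eta h$ for a regularization of order one, and put $n=N+m+d$. By Lemma \ref{reg}, for small $\eta>0$ the function $h_\eta$ is a smooth zero solution on $U_{a_2}$ and
\[
\|h_\eta\|_{U_{a_2},m}\leq C\eta^{-n},\qquad|\langle h-h_\eta,\varphi\rangle|\leq C\eta\|\varphi\|_{N+1},\quad\varphi\in\D(U_{a_1}).
\]
We normalize $h_\eta$ and apply Proposition \ref{runge} with the levels $a_1<a_2<c+1$ and the accuracy $\eta^{n+1}$. This gives zero solutions $r_\eta\in L^2(U_{c+1})$ such that, with $B=n+s(n+1)$,
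\begin{equation}\label{weak}
\|r_\eta\|_{L^2(U_{c+1})}\leq C\eta^{-B},\qquad|\langle h-r_\eta,\varphi\rangle|\leq C\eta\|\varphi\|_{N+1},\quad\varphi\in\D(U_{a_1}).
\end{equation}

Now put $A=N+d+2$. From here on, $(S_\varepsilon)$ denotes a regularization of some order $L>AB$. For large $\nu$ we write
\[
\Sigma_\nu=S_{2^{-\nu}},\qquad D_\nu=\Sigma_{\nu+1}-\Sigma_\nu,\qquad r^\nu=r_{2^{-A\nu}} .
\]
For a large $\nu_0$ we define
\[
\tilde h=\Sigma_{\nu_0}r^{\nu_0}+\sum_{\nu\geq\nu_0}D_\nu r^\nu .
\]
Lemma \ref{reg}$(iii)$ and \eqref{weak} yield
\[
|\langle D_\nu r^\nu,\varphi\rangle|=|\langle r^\nu,D_\nu^t\varphi\rangle|\leq C2^{\nu(AB-L)}\|\varphi\|_L,\qquad\varphi\in\D(U_c).
\]
So the series converges in $\D'(U_c)$. Each of its terms is a zero solution, whence $P\tilde h=0$.

In $\D'(U_a)$ we have $h=\Sigma_{\nu_0}h+\sum_{\nu\geq\nu_0}D_\nu h$, and thus
\[
h-\tilde h=\Sigma_{\nu_0}(h-r^{\nu_0})+\sum_{\nu\geq\nu_0}D_\nu(h-r^\nu).
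\]
By \eqref{weak} and Lemma \ref{reg}$(i)$, the functions $\Sigma_\nu(h-r^\nu)$ and $D_\nu(h-r^\nu)$ are smooth on $U_a$ and bounded there by
\[
C2^{-A\nu}2^{\nu(N+1+d)}=C2^{-\nu}.
\]
Hence $h-\tilde h$ is continuous on $U_a$ and bounded by $C2^{-\nu_0}$, where $C$ is independent of $\nu_0$. The result follows by taking $\nu_0$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-convex}]
Let $f\in\D'(U)$. We construct $u_j\in\D'(U_{j+1})$, $j\geq1$, such that $Pu_j=f$ and $u_{j+1}-u_j$ is a function bounded by $2^{-j}$ on $U_j$. Lemma \ref{semiglobal}$(ii)$ provides $u_1$. Suppose that $u_j$ has been found, and let $v\in\D'(U_{j+2})$ be any solution of $Pv=f$. Apply Proposition \ref{runge-dist} to $h=u_j-v$ with the levels $j<j+1<j+2$ and $\delta=2^{-j}$, and put $u_{j+1}=v+\tilde h$. The sequence $(u_j)$ converges in $\D'(U_k)$ for every $k$. Its limit $u\in\D'(U)$ satisfies $Pu=f$.

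Next, let $f\in\E(U)$ and $c\in\R$. Choose a small open ball $O$ around $0\in\g$ with $e^{O}\overline{U_c}\subseteq U$. By \eqref{kernel}, every test function supported in $e^{O}g_0$ is of the form $S^\rho\delta_{g_0}$ with $\rho\in\D(O)$. A partition of unity therefore gives a finite representation $f=\sum_iS^{\rho_i}\delta_{g_i}$ on $U_c$, with $g_i\in\overline{U_c}$. By the first part there are $E_i\in\D'(U)$ with $PE_i=\delta_{g_i}$. Then $\sum_iS^{\rho_i}E_i$ is a smooth solution of $Pu=f$ in $U_c$.

Finally, let $h\in\E(U_b)$ be a zero solution and let $a<a'<b<c$. Take $\tilde h$ from Proposition \ref{runge-dist} for the levels $a'<b<c+1$. For small $\varepsilon$ the function $S_\varepsilon\tilde h$ is a smooth zero solution on $U_c$, and
\[
\|h-S_\varepsilon\tilde h\|_{U_a,k}\leq\|h-S_\varepsilon h\|_{U_a,k}+C\delta\varepsilon^{-k-d}.
\]
The right-hand side becomes arbitrarily small if we choose first $\varepsilon$ and then $\delta$. The above construction can thus be carried out with smooth $u_j$ satisfying $\|u_{j+1}-u_j\|_{U_j,j}\leq2^{-j}$. Its limit belongs to $\E(U)$.
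\end{proof}

\section{Consequences for Lie groups}\label{sect-solv}

\subsection{Arbitrary groups}
Theorem \ref{main-convex} sharpens the local solvability theorem of Duflo \cite{Du}, and its proof does not use that theorem.

\begin{corollary}
In every connected Lie group, each point has a basis of open neighborhoods $U$ such that all non-zero semi-invariant differential operators are surjective on $\D'(U)$ and on $\E(U)$.
\end{corollary}
\begin{proof}
By left invariance it is enough to consider the identity. The function $\psi_0(g)=|\log g|^2$ is strictly convex near this point. For small $r>0$, the function $1/(r-\psi_0)$ is a strictly convex exhaustion function of $\{\psi_0<r\}$.
\end{proof}

\subsection{Solvable groups}
We use the following facts about a simply connected solvable Lie group \cite[Chapter XII]{Ho}. It is diffeomorphic to $\R^d$, its connected Lie subgroups are closed and simply connected, and it has no non-trivial compact subgroup. In view of Theorem \ref{main-convex}, the next result proves Theorem \ref{main-solv}.

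\begin{proposition}\label{exhaustion}
Every simply connected solvable Lie group $G$ that satisfies \eqref{sector} has a strictly convex exhaustion function.
\end{proposition}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $\mathfrak v$ be a minimal non-zero ideal of $\g$. It is abelian. By Lie's theorem we may identify it with $\R$ or $\C$ in such a way that $\ad X$ acts on $\mathfrak v$ as multiplication by a scalar $\ell(X)$. Condition \eqref{sector} gives
\begin{equation}\label{resquare}
\re\big(\ell(X)^2\big)\geq0,\qquad X\in\g .
\end{equation}
The group $Q=G/\exp\mathfrak v$ is simply connected and solvable, and it satisfies \eqref{sector}. By induction it has a strictly convex exhaustion function $\psi_Q$. We write $\bar X$ for the class of $X$ in $\g/\mathfrak v$ and fix a norm on this space. The form $\ell$ vanishes on $\mathfrak v+[\g,\g]$, so it integrates to an additive character $\Lambda$ of $Q$.

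The bundle $G\to Q$ has contractible fibres and hence a smooth section $\sigma$. We obtain global coordinates $(v,q)\in\mathfrak v\times Q$ on $G$ by writing $g=e^v\sigma(q)$. Note that $\Ad(g)$ acts on $\mathfrak v$ as multiplication by $e^{\Lambda(q)}$.

Consider a curve $g(t)=g_0e^{tX}$ with coordinates $(v(t),q(t))$. Then $q(t)=q_0e^{t\bar X}$, and $\Lambda(q(t))$ has the constant derivative $\ell(X)$. Moreover,
\begin{equation}\label{velocity}
X=g^{-1}\dot g=e^{-\Lambda(q)}\dot v+\beta_q(\bar X),
\end{equation}
where $\beta$ is the pull-back under $\sigma$ of the Maurer--Cartan form of $G$. Thus $\beta_q$ is linear and depends smoothly on $q$. Differentiating \eqref{velocity}, we see that $\ddot v-\ell(X)\dot v$ is a quadratic form in $\bar X$ whose coefficients depend only on $q$. For $y=e^{-\Lambda(q)/2}v$ it follows that
\[
\ddot y=e^{-\Lambda(q)/2}\big(\ddot v-\ell(X)\dot v+\tfrac14\ell(X)^2v\big)=\tfrac14\ell(X)^2y+B_q(\bar X),
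\]
where $|B_q(\bar X)|\leq b(q)|\bar X|^2$ for a continuous function $b$ on $Q$.

Let $\theta=(1+|y|^2)^{1/2}$. By the Cauchy--Schwarz inequality and \eqref{resquare},
\[
\ddot\theta=\frac{|\dot y|^2}{\theta}-\frac{(\re(\bar y\dot y))^2}{\theta^3}+\frac{\re(\bar y\ddot y)}{\theta}\geq\frac{|\dot y|^2}{\theta^3}-b(q)|\bar X|^2 .
\]
The sublevel sets of $\psi_Q$ are compact. Hence there is a smooth convex function $\kappa$ on $\R$ with $\kappa'\geq1$ and
\[
\kappa'(\psi_Q(q))\,\frac{d^2}{dt^2}\psi_Q(qe^{t\bar X})\Big|_{t=0}\geq(b(q)+1)|\bar X|^2
\]
for all $q$ and $\bar X$. Set $\psi=\theta+\kappa\circ\psi_Q$. This is an exhaustion function of $G$, since $(y,q)$ are global coordinates. Along $g(t)$ we have
\[
\ddot\psi\geq\theta^{-3}|\dot y|^2+|\bar X|^2 .
\]
If $\bar X=0$, then $\dot y=e^{\Lambda(q)/2}X$ by \eqref{velocity}. Therefore $\ddot\psi>0$ for all $X\neq0$.
\end{proof}

\begin{remark}
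Theorem \ref{main-solv} also gives solutions that depend on a parameter. If $G$ satisfies its hypotheses, then so does $G\times\R^n$. Hence $P$ is surjective on $\D'(G\times\R^n)$. By a result of Bonet and Doma\'nski \cite[Proposition 8.3]{BD}, the case $n=1$ means that the kernel of $P$ in $\D'(G)$ has the property $(P\Omega)$.
\end{remark}

\subsection{Casimir operators}
Let $G$ be simply connected and solvable, and suppose that $\g$ carries an invariant non-degenerate symmetric bilinear form. The associated Casimir operator $\square$ is the Laplacian of a bi-invariant pseudo-Riemannian metric. Its bicharacteristics project onto the curves $t\mapsto ge^{tX}$ with $X\neq0$ isotropic. None of these curves stays in a compact set, because $G$ has no non-trivial compact subgroup. So $\square$ is of real principal type.

For an operator of real principal type, a theorem of Duistermaat and H\"ormander (\cite{DH}, \cite[Theorem 26.1.9]{H4}) states that the induced map $\D'(G)\to\D'(G)/\E(G)$ is surjective if and only if the following condition holds:
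\begin{itemize}
\item[$(*)$] For every compact $K\subseteq G$ there is a compact $K'\subseteq G$ such that every bicharacteristic interval with end points over $K$ lies over $K'$.
\end{itemize}
Since $\square\,\E(G)=\E(G)$ by \cite{Ro,DW}, the operator $\square$ is surjective on $\D'(G)$ if and only if $(*)$ holds. The failure of $(*)$ in the next lemma is the refocusing of light rays that Penrose \cite{Pe} observed for plane waves.

\begin{lemma}\label{casimir}\mbox{}
\begin{itemize}
\item[$(i)$] If $G$ is exponential, then $\square$ is surjective on $\D'(G)$.
\item[$(ii)$] If $\ad X$ has a non-zero purely imaginary eigenvalue for some isotropic $X\in\g$, then $\square$ is not surjective on $\D'(G)$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ If $g$ and $ge^X$ belong to $K$, then $X$ belongs to the compact set $\log(K^{-1}K)$. This implies $(*)$.

$(ii)$ After rescaling $X$ we may assume that the eigenvalue is $2\pi i$. Then there is $Y\in\g\setminus\{0\}$ with $\Ad(e^{X/2})Y=-Y$. For $s\in\R$ the curve
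\[
\gamma_s(t)=e^{sY}e^{tX}e^{-sY}=\exp\big(t\Ad(e^{sY})X\big)
\]
is the projection of a bicharacteristic. We have
\[
\gamma_s(0)=e^0,\qquad\gamma_s(1)=e^X,\qquad\gamma_s(1/2)=e^{2sY}e^{X/2}.
\]
The end points are independent of $s$, while the set $\{\gamma_s(1/2)\,|\,s\in\R\}$ is not relatively compact. So $(*)$ fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-counter}]
$(i)$ The oscillator algebra has a basis $X_0,X_1,X_2,X_3$ whose non-zero brackets are
\[
[X_0,X_1]=X_2,\qquad[X_0,X_2]=-X_1,\qquad[X_1,X_2]=X_3 .
\]
Its Casimir operator is $2X_0X_3+X_1^2+X_2^2$. The vector $X_0$ is isotropic and $\ad X_0$ has the eigenvalue $i$. Hence Lemma \ref{casimir}$(ii)$ applies.

$(ii)$ The Lie algebra $\g\ltimes\g^*$ is solvable. The duality between $\g$ and $\g^*$ defines an invariant non-degenerate form on it, for which $\g$ is isotropic. The eigenvalues of $\ad(X,\xi)$ are those of $\ad X$ on $\g$ and their negatives. If $G$ is exponential, then so is $T^*G$, and Lemma \ref{casimir}$(i)$ applies. Otherwise some $X\in\g$ satisfies the hypothesis of Lemma \ref{casimir}$(ii)$.
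\end{proof}

Theorems \ref{main-solv} and \ref{main-counter} leave one natural class of groups undecided.

\begin{problem}\label{prob}
Let $G$ be an exponential Lie group that does not satisfy \eqref{sector}. Is every non-zero bi-invariant differential operator on $G$ surjective on $\D'(G)$?
\end{problem}

\noindent Lemma \ref{casimir}$(i)$ gives a positive answer for Casimir operators. Condition \eqref{sector} was used only through \eqref{resquare}, in the construction of a convex exhaustion function. For the general case one might look for a version of Theorem \ref{carleman} in which the weight also depends on the frequency.

\end{document}
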